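\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{example}{Example}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{pr}{Problem}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\R}{\mathbb R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Frenkel--Kontorova kinks:\\ {\Large motion without radiation}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study kinks moving at constant speed in the Frenkel--Kontorova chain, also called the discrete sine-Gordon equation. In 1984 M.~Peyrard and M.~Kruskal found numerically that a moving kink radiates, whereas bound groups of kinks travel without loss at special speeds. We prove both statements for speeds in any closed subinterval of $(0.2172\ldots,1)$ and every sufficiently small lattice step. Travelling kinks of charge $0$ or $\pm1$ do not exist. Kinks of each charge $N\ge2$ do exist, at speeds that become dense as the step tends to zero. The main estimate determines the exponentially small radiation of one kink up to a constant factor. It comes from a Fourier analysis uniform in the lattice step, resembling the treatment of Feynman checkers by M.~Skopenkov and A.~Ustinov.
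\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{Frenkel--Kontorova chain} with lattice step $h>0$ is the system
\begin{equation}\label{FK}
\ddot u_n=\frac{u_{n+1}-2u_n+u_{n-1}}{h^2}-\sin u_n,\qquad n\in\mathbb Z.
\end{equation}
It describes a row of atoms in a periodic potential, or a row of pendulums joined by springs. We determine which twists can run along a fine chain forever without changing shape.

\subsection{Motivation}

A twist by $2\pi$, called a \emph{kink}, is the standard model of a dislocation in a crystal and of a flux quantum in an array of Josephson junctions \cite{BK}. In the continuum limit it moves freely at any speed $c<1$. On the lattice, for every $c>0$ there is a linear wave with phase velocity $c$, and the kink is expected to lose energy to that wave.

This effect is smaller than every power of $h$, so no finite expansion in $h$ can detect it. One has to control the solution at frequencies of order $1/h$ while $h$ tends to zero.

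\subsection{Background}

\textbf{Numerical observations.} In 1965 W.~Atkinson and N.~Cabrera computed the radiation of a moving dislocation for a piecewise quadratic potential \cite{AC}. In 1984 M.~Peyrard and M.~Kruskal simulated~\eqref{FK} itself \cite{PK}. They saw that a $2\pi$-kink radiates and slows down, but that twists by $4\pi$ and $6\pi$ can travel steadily at particular speeds. Profiles of such waves were computed by A.~Savin--Y.~Zolotaryuk--J.~Eilbeck \cite{SZE} and A.~Aigner--A.~Champneys--V.~Rothos \cite{ACR}. The latter paper relates their existence to the presence of just one resonant wave. Similar bound states were found in continuum models with higher dispersion \cite{AEL,CK} and in equations of Schr\"odinger type \cite{YA}.

\textbf{Rigorous work on lattices.} G.~Iooss and K.~Kirchg\"assner constructed small travelling waves with oscillating tails \cite{IK}. G.~Iooss and D.~Pelinovsky derived a fourth-order normal form for kinks near $c=1$ \cite{IP}. C.-F.~Kreiner and J.~Zimmer found supersonic waves of~\eqref{FK} joining \emph{unstable} equilibria \cite{KZ}. B.~Buffoni, H.~Schwetlick, and J.~Zimmer constructed subsonic waves with oscillating tails for nearly piecewise quadratic potentials \cite{BSZ}. For the Schr\"odinger lattice, see the conditional persistence theory of \cite{PMC} and the long-lived approximate waves of \cite{BF}. We know of no proof of either observation of Peyrard and Kruskal for equation~\eqref{FK}.

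\textbf{Exponentially small effects.} Nonexistence of solitary waves caused by such effects was proved for water-wave equations by C.~Amick--J.~McLeod \cite{AM} and S.~Sun \cite{Sun}. T.~Akylas and T.-S.~Yang showed formally that the radiation is governed by a Volterra equation for the Fourier transform of the wave \cite{AY}. For lattice kinks, the radiation has been computed by matched asymptotics and numerics \cite{OPB}. A.~Mielke, P.~Holmes, and O.~O'Reilly showed how a loop at a reversible saddle-center produces cascades of multiple loops \cite{MHO}.

\textbf{Feynman checkers.} M.~Skopenkov and A.~Ustinov proved an asymptotic formula for a lattice Dirac propagator whose error is \emph{uniform in the lattice step} \cite{SU}. They pass to the Fourier transform, keep the exact lattice dispersion relation, and estimate bounded frequencies and frequencies up to the lattice scale with different parameters. This lets them take a simultaneous limit where only iterated limits had been accessible.

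\subsection{Contributions}

We apply Fourier analysis to a nonlinear lattice equation and obtain the radiation of a single kink up to a constant factor (Proposition~\ref{main}). It follows that a single kink cannot travel steadily (Theorem~\ref{no}), and that a group of $N$ kinks can, for every $N\ge2$ (Theorem~\ref{yes}).

Our splitting of the frequency range resembles that in \cite{SU}. The Volterra structure on the Fourier side is an idea of \cite{AY}, the use of positivity to exclude cancellation follows \cite{AM,Sun}, and the use of reversibility and a rapidly turning phase follows \cite{MHO}. The reduction in \S\ref{s-red} is a version of the center manifold construction \cite{VI,IK}.

Our results concern small $h$ and speeds with one resonant wave. They do not cover coarse lattices, on which the simulations of \cite{PK} were run, and they do not address stability.

\subsection{Organization of the paper}

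The definition and the theorems are in \S\ref{s-res}, and the remaining questions are in \S\ref{s-open}. All proofs are collected in \S\ref{s-proofs}. They use only textbook analysis and no numerical computation.

\section{Travelling kinks}\label{s-res}

{\hrule\smallskip\footnotesize
\noindent\textbf{Question:} can a twist by $2\pi N$ move along the chain at constant speed without radiating?

\noindent\textbf{Assumptions:} no friction or driving force, small lattice step, one resonant wave.

\noindent\textbf{Results:} no for $|N|\le1$; yes, at special speeds, for each $|N|\ge2$.
\smallskip\hrule}

\subsection{Definition and examples}

The function $u_n(t)=U(nh-ct)$ solves~\eqref{FK} if and only if
\begin{equation}\label{prof}
\frac{U(y+h)-2U(y)+U(y-h)}{h^2}-c^2U''(y)=\sin U(y).
\end{equation}

\begin{definition}
A \emph{travelling kink of charge $N\in\mathbb Z$ and speed $c$} is a nonconstant $C^2$ solution $U\colon\R\to\R$ of~\eqref{prof} with $U(-\infty)=0$ and $U(+\infty)=2\pi N$.

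Set $c_0:=\max_{s\ge\pi}|\sin s|/s=0.2172\ldots$. For $c_0<c<1$, the \emph{resonant wavenumber} $\lambda=\lambda(c)\in(0,2\pi)$ is the unique positive root of $2|\sin(\lambda/2)|=c\lambda$.
\end{definition}

No monotonicity, symmetry, or rate of convergence is required of $U$.

\begin{example}[Continuum]
The limiting equation $(1-c^2)U''=\sin U$ has the kink $4\arctan\exp(y/\sqrt{1-c^2})$ of charge $1$ for each $c<1$. It has no kinks of charge $N\ge2$.
\end{example}

\subsection{Nonexistence and existence}

On the lattice the situation is the opposite.

\begin{theorem}[No single kinks]\label{no}
For each closed interval $J\subset(c_0,1)$ there is $h_0>0$ such that for all $c\in J$ and $0<h<h_0$ there are no travelling kinks of charge $0$ or $\pm1$. For each such pair $(c,h)$ there is at most one travelling kink, up to translation and change of sign.
\end{theorem}

\begin{theorem}[Kinks of each higher charge]\label{yes}
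For each closed interval $J\subset(c_0,1)$ there are $h_0,A>0$ with the following property. For each $0<h<h_0$ and each integer $N\ge2$, every subinterval of $J$ of length $Ah$ contains a speed $c$ for which a travelling kink $U$ of charge $N$ exists. The kink approaches its limits exponentially, and
\begin{gather*}
U(y)=\sum_{j=1}^N4\arctan\exp\frac{y-y_j}{\sqrt{1-c^2}}+o(1),\\
y_{j+1}-y_j=\frac{\pi\lambda(1-c^2)}{h}-2\sqrt{1-c^2}\,\log\frac1h+O(1)
\end{gather*}
for some points $y_1<\dots<y_N$.
\end{theorem}

From now on, $O(\cdot)$, $\asymp$, and $C$ involve constants depending only on $J$, unless stated otherwise. The symbol $o(1)$ denotes a quantity tending to $0$ as $h\to0$, uniformly in all the other variables. In particular, the estimates in Theorem~\ref{yes} are uniform in $y$ and $N$.

\subsection{Physical interpretation}

Each kink in the group emits a resonant wave of exponentially small amplitude. At the special speeds the $N$ waves cancel outside the group. What remains is trapped between neighboring kinks and balances their repulsion. The repulsion decays exponentially with distance, which explains a spacing of order $1/h$. For instance, near $c=2/\pi$ we have $\lambda\approx\pi$, and neighbors are about $(\pi^2-4)/h^2$ lattice sites apart.

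\section{Open problems}\label{s-open}

For $c<c_0$ there are at least three resonant waves, and the monotonicity in Lemma~\ref{energy} is lost.

\begin{pr}
Is it true that for each $0<c<c_0$ and all small $h$ there are no travelling kinks of any charge?
\end{pr}

\begin{pr}
Do Theorem~\ref{no} and the existence part of Theorem~\ref{yes} have analogues for $h$ of order $1$?
\end{pr}

\begin{pr}
Are any of the kinks in Theorem~\ref{yes} linearly stable?
\end{pr}

\section{Proofs}\label{s-proofs}

The subsections depend on each other as follows:
$$
\boxed{\text{\ref{s-prop}. Propagator}}\to\boxed{\text{\ref{s-red}. Reduction}}\to\boxed{\text{\ref{s-main}. Radiation}}\to\boxed{\text{\ref{s-one}. Theorem~\ref{no}}}\to\boxed{\text{\ref{s-many}. Theorem~\ref{yes}}}
$$
Throughout, $c\in J$ and $h$ is sufficiently small in terms of $J$. We write $\hat f(p)=\int f(x)e^{-ipx}\,dx$ and $\partial=d/dx$.

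\subsection{The lattice propagator: residues (Lemma~\ref{prop})}\label{s-prop}

Define $\ep>0$ by $2\cosh\ep-2-c^2\ep^2=h^2$, so that $\ep=h(1-c^2)^{-1/2}(1+O(h^2))$. For $\phi(x):=U(hx/\ep)$, equation~\eqref{prof} becomes
\begin{equation}\label{eq}
P(-i\partial)\phi=F(\phi):=\phi-\sin\phi,
\end{equation}
where
$$
P(p):=1+p^2m(p),\qquad m(p):=\frac{\ep^2}{h^2}\left(\frac{\sin^2(\ep p/2)}{(\ep p/2)^2}-c^2\right).
$$
The choice of $\ep$ makes $P(\pm i)=0$. Denote the continuum kink by $\phi_0(x):=4\arctan e^x$.

\begin{lemma}\label{prop}
The only real zeros of $P$ are $\pm\La$, where $\La=\lambda\sqrt{1-c^2}/h+O(h)$ and $\La<2\pi/\ep$. For $|\Im p|\le1/2$ we have
\begin{equation}\label{Psize}
|P(p)|\asymp(1+|p|^2)\,\frac{\min\{|p-\La|,|p+\La|\}}{\La+|p|}.
\end{equation}
Moreover,
\begin{equation}\label{pf}
\frac1{P(p)}=\frac a{1+p^2}+\frac b{\La^2-p^2}+\hat S(p),
\end{equation}
where $a=1+O(\ep^2)$, $b>0$, $b\asymp1$, the function $S$ is real and even, and for some $\nu=\nu(J)>0$,
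\begin{equation}\label{S}
\int e^{\nu|x|/\ep}\bigl(|S|+\ep|S'|\bigr)\,dx\le C\ep^2.
\end{equation}
\end{lemma}

\begin{proof}
We have $P(p)=Q(\ep p)/h^2$ with $Q(\xi)=h^2+4\sin^2(\xi/2)-c^2\xi^2$. In each horizontal strip $Q(\xi)\sim-c^2\xi^2$ at infinity. For $h=0$, the real zeros of $Q$ are a double zero at $0$ and simple zeros $\pm\lambda$, because $c_0<c<1$. Choose $\nu<1/4$ so that there are no other zeros in the strip $|\Im\xi|\le2\nu$ for any $c\in J$.

By Rouch\'e's theorem, for small $h$ the zeros in this strip are $\pm i\ep$ and $\pm\lambda_h$, with real $\lambda_h=\lambda+O(h^2)$. Set $\La:=\lambda_h/\ep$. The function $(1+\xi^2)Q(\xi)/((\xi^2+\ep^2)(\lambda_h^2-\xi^2))$ and its reciprocal are analytic in the strip and uniformly bounded on its boundary and at infinity. The maximum principle gives~\eqref{Psize}.

Computing residues, we get
$$
a=\frac{h^2}{\ep\sinh\ep-c^2\ep^2},\qquad b=-\frac{2\lambda_hh^2}{\ep^2Q'(\lambda_h)},\qquad\text{where } Q'(\lambda_h)<0.
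$$
The function $\hat S_0(\xi):=\hat S(\xi/\ep)/h^2$ is analytic in the strip. It is $O(1/(1+|\xi|^2))$ on the boundary and at infinity, hence everywhere in the strip. Plancherel's theorem on the boundary lines bounds $e^{2\nu|y|}S_0$ and $e^{2\nu|y|}S_0'$ in $L^2$. Since $S(x)=h^2\ep^{-1}S_0(x/\ep)$, the Cauchy--Schwarz inequality gives~\eqref{S}.
\end{proof}

\subsection{Reduction to four dimensions: contraction and energy (Lemmas~\ref{red}--\ref{first})}\label{s-red}

Decomposition~\eqref{pf} suggests the system
\begin{equation}\label{sys}
\theta''=\theta-F(\phi),\qquad \eta''+\La^2\eta=bF(\phi),\qquad \phi=a\theta+\eta+S*F(\phi).
\end{equation}
Put $\zeta:=\eta'+i\La\eta$ and $z:=(\theta,\theta',\zeta)\in\R^2\times\mathbb C$. The first two equations read
$$
z'=Bz+F(\phi)v,\qquad B(\theta,\theta',\zeta):=(\theta',\theta,i\La\zeta),\qquad v:=(0,-1,b).
$$
We use two norms, $|z|:=|\theta|+|\theta'|+|\zeta|$ and $\|z\|:=|\theta|+|\theta'|+|\zeta|/\La$. In both of them $e^{xB}$ has norm at most $e^{|x|}$.

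Since $P(0)=1$, we have $a+b/\La^2+\hat S(0)=1$. So $\phi=\pi$, $z=z_*:=(\pi,0,i\pi b/\La)$ is a constant solution. The system is invariant under translations, under change of sign, under the \emph{shift} $(\phi,z)\mapsto(\phi+2\pi,z+2z_*)$, and under the \emph{reflection about $k\pi$}, $k\in\mathbb Z$:
$$
\phi(x)\mapsto2k\pi-\phi(-x),\qquad z(x)\mapsto2kz_*+\bigl(-\theta(-x),\theta'(-x),\overline{\zeta(-x)}\bigr).
$$

\begin{lemma}[Reduction]\label{red}
There is $\gamma=\gamma(J)$ such that the following holds.

\textup{(A)} For each $z_0$, system~\eqref{sys} has a unique solution with $z(0)=z_0$ and with $e^{-\gamma|x|}\phi$ continuous and bounded. It depends continuously on $(z_0,c)$, and $\phi$ solves~\eqref{eq}. For two such solutions, with $d:=z-\tilde z$, we have
\begin{equation}\label{lip}
|(\phi-\tilde\phi)(x+y)|+\|d(x+y)\|+|d_\zeta(x+y)-e^{i\La y}d_\zeta(x)|\le Ce^{\gamma|y|}\|d(x)\|.
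\end{equation}

\textup{(B)} Each bounded solution $\phi$ of~\eqref{eq} arises in this way. If $\phi\to2\pi N$ at one end of the line, then $z\to2Nz_*$ there.
\end{lemma}

\begin{proof}
(A) Substitute $z(x)=e^{xB}z_0+\int_0^xe^{(x-y)B}vF(\phi(y))\,dy$ into the last equation of~\eqref{sys}. This is a fixed-point problem for $\phi$ in the norm $\sup e^{-\gamma|x|}|\phi|$. Since $|F'|\le2$, its Lipschitz constant is at most $C/(\gamma-1)+C\ep^2$, which is less than $1/2$ for large $\gamma$ and small $h$. The term containing $z_0$ is at most $Ce^{|x|}\|z_0\|$, and all the kernels depend continuously on $c$. This gives existence, uniqueness, continuity, and~\eqref{lip}.

By the Paley--Wiener theorem, $P/(1+p^2)$ and $P/(\La^2-p^2)$ are Fourier transforms of compactly supported distributions. So we may apply $P(-i\partial)$ to the last equation of~\eqref{sys}, and~\eqref{pf} gives~\eqref{eq}. The latter equation shows that $\phi$ is smooth.

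(B) Put $\theta:=\frac12e^{-|x|}*F(\phi)$ and $\eta:=\phi-a\theta-S*F(\phi)$. Then $\eta''+\La^2\eta=bF(\phi)$ by~\eqref{pf} and~\eqref{eq}. The limits of $\theta,\theta',\eta,\eta''$ are read off these formulae, and $\eta'\to0$ because $\eta$ converges and $\eta''\to0$.
\end{proof}

Below, a \emph{solution} means one given by this lemma. By uniqueness, $\phi(x)=\Phi(z(x))$ for a Lipschitz function $\Phi$, so $z$ solves an autonomous differential equation. By~\eqref{S} and~\eqref{lip},
\begin{equation}\label{phi}
\phi=a\theta+\Im\zeta/\La+O(\ep^2\|z\|),\qquad \phi'=a\theta'+\Re\zeta+O(\ep\|z\|).
\end{equation}
The same formulae hold for the difference of two solutions. We also use
$$
|F(\phi)-F(\tilde\phi)|\le C(\|z\|+\|\tilde z\|)^2\|z-\tilde z\|,
$$
which follows from $0\le F'(\phi)\le\phi^2/2$.

Define the \emph{energy}, writing $F(y)$ for $F(\phi(y))$:
\begin{gather*}
\HH:=\frac a2(\theta'^2-\theta^2)-\frac{|\zeta|^2}{2b}+\frac{\phi^2}2-1+\cos\phi-Y,\\
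Y(x):=\iint_{y<x<y'}S'(y-y')F(y)F(y')\,dy\,dy'.
\end{gather*}
Since $\int e^{2\gamma|x|}|xS'|\,dx\le C\ep^2$, estimate~\eqref{lip} gives
\begin{equation}\label{Y}
|Y-\tilde Y|\le C\ep^2(\|z\|+\|\tilde z\|)\|z-\tilde z\|.
\end{equation}

\begin{lemma}[Energy]\label{energy}
The energy is constant along each solution and is invariant under the above symmetries. Suppose $\HH=0$. Then, wherever $|\theta|\le\pi$,
\begin{equation}\label{en}
\theta'^2=4\sin^2\frac\theta2+\frac{|\zeta|^2}b+O(\ep|\zeta||z|+\ep^2|z|^2),\qquad |\theta'|\asymp|z|.
\end{equation}
Unless the solution is constant, $\theta'$ never vanishes. If $|\theta|\le\pi$ on $[x,x']$, then
\begin{equation}\label{var}
|\zeta(x')-e^{i\La(x'-x)}\zeta(x)|\le C\ep(|z(x)|+|z(x')|).
\end{equation}
\end{lemma}

\begin{proof}
Since $S'$ is odd, $Y'=F\cdot(S'*F)$. Hence $\HH'=F\cdot(-a\theta'-\eta'+\phi'-S'*F)=0$. The shift changes $\HH$ by
$$
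2\pi(\phi-a\theta-\eta-S*F)+2\pi^2(1-a-b/\La^2-\hat S(0))=0.
$$
Invariance under $\phi\mapsto-\phi$ and $x\mapsto-x$ is clear.

The first formula in~\eqref{en} follows from~\eqref{phi} and~\eqref{Y}, and it implies the second. If $\theta'(x)=0$, then after a shift $|\theta(x)|\le\pi$. Thus $z(x)=0$, and the solution is constant.

Finally, integrate by parts in $b\int_x^{x'}e^{i\La(x'-y)}F(y)\,dy$. The boundary terms are bounded by the right side of~\eqref{var}. So is the remaining integral, because $|\partial F(\phi)|\le C|z|\le C|\theta'|$ and $\theta$ is monotone.
\end{proof}

We shall also use the coordinates $\theta_u:=(\theta+\theta')/2$ and $\theta_s:=(\theta-\theta')/2$. They satisfy
\begin{equation}\label{us}
\theta_u'=\theta_u-F/2,\qquad\theta_s'=-\theta_s+F/2.
\end{equation}

\begin{lemma}[The first kink]\label{first}
There is a unique solution $(z^-,\phi^-)$ with $z^-(-\infty)=0$, $(\theta^-)'>0$, and $\theta^-(0)=\pi$. It depends continuously on $c$, and for $x\le0$ it satisfies
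\begin{gather*}
|z^-|\le Ce^x,\qquad|\zeta^-|\le C\ep e^x,\qquad|\phi^--\phi_0|\le C\ep^2e^{3x/4},\\
(\theta^-)'=2(1+O(\ep^2))\sin(\theta^-/2).
\end{gather*}
\end{lemma}

\begin{proof}
For sufficiently negative $x_0$, the equation
\begin{equation}\label{volt}
z(x)=e^x(1,1,0)+\int_{-\infty}^xe^{(x-y)B}vF(\Phi(z(y)))\,dy
\end{equation}
defines a contraction of the ball $\sup_{x\le x_0}e^{-x}|z|\le3$. The fixed point depends continuously on $c$, and extends to a solution with $z(-\infty)=0$ and $\theta'>0$.

Now take any solution with these two properties. It has $\HH=0$. Letting the left endpoint in~\eqref{var} tend to $-\infty$, we get $|\zeta|\le C\ep|z|$ as long as $\theta\le\pi$. Then~\eqref{en} gives $|z|\asymp\theta$ and $\theta'=2(1+O(\ep^2))\sin(\theta/2)$.

So $\theta$ reaches $\pi$, and after a translation $\theta(x)=\phi_0(x+O(\ep^2|x|))$ for $x\le0$. With~\eqref{phi}, this proves the bound for $\phi-\phi_0$. By~\eqref{us}, $(\log\theta_u)'=1+O(\theta^2)$, and hence $|z|\asymp e^x$. By variation of constants, a translate of $z$ solves~\eqref{volt}. This proves uniqueness.
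\end{proof}

Let $(z^+,\phi^+)$ be the reflection of $(z^-,\phi^-)$ about $\pi$. Then
\begin{equation}\label{beta}
z^-(0)-z^+(0)=(0,0,2i\beta),\qquad\text{where }\beta:=\Im\zeta^-(0)-\pi b/\La=O(\ep).
\end{equation}
The number $\beta$ measures the radiation of one kink.

\subsection{The main estimate: Fourier transform up to the lattice scale (Proposition~\ref{main})}\label{s-main}

\begin{proposition}[Radiation of one kink]\label{main}
We have $\beta<0$ and $|\beta|\asymp\La e^{-\pi\La/2}$.
\end{proposition}

We shall express $\beta$ through a Fourier transform at the frequency $\La$. There the kink cannot be replaced by $\phi_0$, because the relative error $\ep^2p^2$ is of order $1$. The proof has $5$ steps:
\begin{description}
\item[Step 1:] gluing $\phi^-$ to $\phi^+$ and deriving a cubic equation for the Fourier transform;
\item[Step 2:] bounding a truncated version of this equation at frequencies up to $\delta/\ep$;
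\item[Step 3:] bounding it at the remaining frequencies and solving it;
\item[Step 4:] showing that the solution is positive;
\item[Step 5:] comparing it with the true Fourier transform.
\end{description}

\begin{proof}
For a function $H$ on the strip $\Sigma:=\{|\Im p|\le1/2\}$ and for real $p$, put
$$
H^*(p):=\sup_{|s|\le1/2}|H(p+is)|,\qquad\|H\|_1:=\int H^*\,dp,\qquad\|H\|_\infty:=\sup H^*.
$$
Also put
$$
E(p):=e^{-\pi|p|/2},\qquad\Pi(p):=(1+p^2)\frac{1+\bigl||p|-\La\bigr|}{\La+|p|}.
$$
We have $(1+|p|)/\Pi\le C/(1+|p|)+C/(1+||p|-\La|)$. Hence $\Pi\ge(1+|p|)/C$, the function $(1+|p|)/\Pi$ is bounded in $L^2$, and $1/\Pi$ is bounded in $L^1$, uniformly in $h$.

By~\eqref{Psize}, the inequality
\begin{equation}\label{div}
H^*\le C(PH)^*/\Pi
\end{equation}
holds pointwise for $||p|-\La|\ge1$. If $H$ is analytic, it also holds after integration over $||p|-\La|\le1$. Indeed, $|P|\ge\La/C$ there outside the discs $|p\mp\La|<1/4$. Inside these discs, Cauchy's formula bounds $|H|$ by its integral over the annuli $1/3\le|p\mp\La|\le1/2$.

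\smallskip
\textbf{Step 1.} Take a smooth function $\chi$ with $\chi=1$ on $(-\infty,-1]$ and $\chi(x)+\chi(-x)=1$. Put
$$
\psi:=\chi\phi^-+(1-\chi)\phi^+,\qquad g:=\psi',\qquad G:=\hat g,\qquad\tau:=P(-i\partial)\psi-F(\psi).
$$
Then $\psi(-x)=2\pi-\psi(x)$, so $g$ is even and $\tau$ is odd.

By~\eqref{lip}, \eqref{phi}, and~\eqref{beta}, on $[-3,3]$ the difference $\phi^--\phi^+$ is $O(\ep|\beta|)$ and its derivative is $O(|\beta|)$. The commutator of $P(-i\partial)$ with $\chi$ is bounded from $C^1$ to $C^0$, uniformly in $h$. Hence $\tau=O(|\beta|)$, and $\tau$ vanishes outside $[-2,2]$.

By Lemma~\ref{first}, $|g|\le Ce^{-|x|}$ and $|\psi-\phi_0|\le C\ep^2e^{-3|x|/4}$. For fixed $h$, all derivatives of $g$ decay like $e^{-|x|}$ by~\eqref{eq}. So $G$ is analytic and rapidly decreasing in $\Sigma$, and
\begin{equation}\label{low}
(G-G_0)^*(p)\le C\ep^2(1+|p|),\qquad\text{where } G_0(p):=\widehat{\phi_0'}(p)=\frac{2\pi}{\cosh(\pi p/2)}.
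\end{equation}
Note that $G_0^*\le4\pi E$, and $G_0\ge2\pi E$ on the real line.

Put $V:=1-\cos\psi$. The definition of $\tau$ gives $\sin\psi=m(-i\partial)g'+\tau$. Therefore
$$
P(-i\partial)g=Vg+\tau',\qquad V'=g\cdot m(-i\partial)g'+g\tau.
$$
The function $\tau_1(x):=\int_{-\infty}^xg\tau$ is $O(|\beta|)$, and it vanishes outside $[-2,2]$ because $g\tau$ is odd. Take the Fourier transform of the second equation, divide by $ip$, and symmetrize. We get
$$
\hat V(p)=\frac1{2\pi}\int K(q,p-q)G(q)G(p-q)\,dq+\hat\tau_1(p),\qquad K(q,r):=\frac{qm(q)+rm(r)}{2(q+r)}.
$$
Thus in $\Sigma$ we have the cubic equation
\begin{equation}\label{cubic}
PG=\NN(G)+Z,\qquad Z:=ip\hat\tau+\widehat{\tau_1g},
\end{equation}
where
$$
\NN(H)(p):=\frac1{4\pi^2}\iint_{\R^2}K(q,r)H(q)H(r)H(p-q-r)\,dq\,dr.
$$

We record four facts. First, $2K$ is a divided difference of the odd function $pm(p)$. Hence
\begin{equation}\label{K}
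|K|\le C,\qquad|K-\tfrac12|\le C\ep^2(1+q^2+r^2).
\end{equation}
Also $|P(p)-1-p^2|\le C\ep^2(1+|p|^4)$ in $\Sigma$.

Second, if $\|H_j\|_1+\|H_j\|_\infty\le C$ for $j=1,2$, then by Young's inequality
\begin{equation}\label{young}
\|\NN(H_1)-\NN(H_2)\|_1+\|\NN(H_1)-\NN(H_2)\|_\infty\le C\|H_1-H_2\|_1.
\end{equation}

Third, $\hat\tau^*(p)\le|\hat\tau(p)|+\int_{-1/2}^{1/2}|\hat\tau'(p+is)|\,ds$, so $\hat\tau^*$ is $O(|\beta|)$ in $L^2$ by Plancherel's theorem. By the Cauchy--Schwarz inequality,
\begin{equation}\label{Z}
\int Z^*/\Pi\,dp\le C|\beta|.
\end{equation}
Similarly, \eqref{div} applied to $PG=\widehat{Vg}+ip\hat\tau$ gives $\|G\|_1\le C$. Clearly $\|G\|_\infty\le C$ as well.

Fourth, $Vg=\partial F(\psi)$ is even, $F(\psi(0))=\pi$, and $\zeta^-(0)=b\int_{-\infty}^0e^{-i\La x}F(\phi^-)\,dx$. Integrating by parts over $x<0$, we get
$$
\widehat{Vg}(\La)=2\Re\bigl(\pi+i\La\zeta^-(0)/b\bigr)+O(|\beta|).
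$$
Since $\widehat{Vg}=\NN(G)+\widehat{\tau_1g}$, this means
\begin{equation}\label{Nbeta}
\NN(G)(\La)=-2\La\beta/b+O(|\beta|).
\end{equation}

\smallskip
\textbf{Step 2.} We choose constants in this order: a large $p_0$, a large $M$, a small $\delta$, a small $\alpha$, and a large $L$. After that we take $h$ small. In Steps~2--3, the letter $C$ does not depend on these five constants. We require
$$
2M\delta^2\le\pi/10,\qquad\delta/\ep\le\La/2,\qquad5\pi e^{-L\delta/3}\le\alpha.
$$
Put $\mu(p):=\La/(\La-|p|)$. Let $\mathcal X$ be the set of even functions $H$ on $\Sigma$, real on $\R$, with the following properties:
\begin{enumerate}
\item[(i)] $H=G$ for $|\Re p|\le p_0$, $H=0$ for $|\Re p|>\La-1$, and $H$ is continuous in between;
\item[(ii)] $(H-G_0)^*(p)\le M\ep^2(1+p^2)E(p)$ for $|p|\le\delta/\ep$;
\item[(iii)] $H^*(p)\le\alpha\mu(p)e^{L\ep|p|}E(p)$ for $\delta/\ep<|p|\le\La-1$.
\end{enumerate}
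By~\eqref{low}, conditions (i) and (ii) are compatible if $M$ is large in terms of $p_0$. Taking $H=G_0$ in the middle region shows that $\mathcal X$ is nonempty. For small $h$, each $H\in\mathcal X$ has $\|H\|_1+\|H\|_\infty\le C$.

Define $\mathcal TH:=\NN(H)/P$ for $p_0<|\Re p|\le\La-1$, and by (i) elsewhere. Let us check (ii) for $\mathcal TH$ and $p_0<p\le\delta/\ep$.

From $E*E(p)=(|p|+2/\pi)E(p)$ we get, for $p\ge1$,
\begin{equation}\label{conv}
\iint(1+q^2)E(q)E(r)E(p-q-r)\,dq\,dr=\Bigl(\frac{p^4}{12}+O(p^3)\Bigr)E(p).
\end{equation}
With any fixed polynomial weight of degree $k$ in place of $1+q^2$, the integral is $O(p^{k+2})E(p)$.

The function $g_0=\phi_0'$ solves $g_0-g_0''=g_0^3/2$. That is, $(1+p^2)G_0$ equals $\NN(G_0)$ with $K$ replaced by $1/2$. So~\eqref{K} gives
$$
(\NN(G_0)-PG_0)^*(p)\le C\ep^2p^4E(p).
$$

Write $H=G_0+\Gamma_1+\Gamma_2$, where $\Gamma_1$ is the restriction of $H-G_0$ to $|\Re q|\le\delta/\ep$. Then $(G_0+\Gamma_1)^*\le4.1\pi E$. Since $\frac{3(4.1\pi)^2}{4\pi^2}\cdot\frac12\cdot\frac1{12}<0.53$, by (ii), \eqref{K}, and~\eqref{conv} we get
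$$
(\NN(G_0+\Gamma_1)-\NN(G_0))^*(p)\le\bigl(0.53+C/p_0+C\delta^2\bigr)M\ep^2p^4E(p).
$$

For $q\ge\delta/\ep$ we have $\mu(q)\le2(1+q-\delta/\ep)$ on the support of $H$. So $\|\Gamma_2\|_1\le Ce^{2\pi L}E(\delta/\ep)$. The function $p^4E(p)$ decreases for $p\ge3$, and thus $\ep^2p^4E(p)\ge\delta^4\ep^{-2}E(\delta/\ep)$. By~\eqref{young}, the contribution of $\Gamma_2$ is therefore $o(1)\,\ep^2p^4E(p)$.

Adding the three bounds, with a suitable choice of $p_0,M,\delta$ we obtain
$$
(\NN(H)-PG_0)^*(p)\le0.8\,M\ep^2p^4E(p).
$$
In the same range $|P(p+is)|\ge(1-C\delta^2)p^2\ge0.9p^2$. This proves (ii) for $\mathcal TH$.

\smallskip
\textbf{Step 3.} Put $\rho:=\pi/2-L\ep\ge3/2$ and $f(q):=5\pi e^{-L\ep|q|}+\alpha$. Each $H\in\mathcal X$ satisfies $H^*(q)\le\mu(q)f(q)e^{-\rho|q|}$ on its support.

Take $p\ge\delta/\ep$ and put $\bar p:=\min\{p,\La-1\}$. Consider $q,r,s\in[1-\La,\La-1]$ with $q+r+s=p$, labelled so that $|q|\ge|r|,|s|$. Put
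$$
t:=|q|+|r|+|s|-\bar p\ge p-\bar p.
$$
Since $|q|\ge\delta/3\ep$, we have $f(q)\le2\alpha$. Since $\La-|q|\ge\max\{1,\,1+|r|+|s|-t\}$, we have
$$
\mu(q)\le\frac{(1+t)\La}{1+|r|+|s|}\le\frac{(1+t)\La}{2\sqrt{|rs|}}.
$$
Since $\La-|r|\ge\max\{1,(\La-t)/2\}$, we have $\mu(r)\le2+t$. Likewise $\mu(s)\le2+t$. Therefore
\begin{equation}\label{triple}
H^*(q)H^*(r)H^*(s)\le C\alpha\La\,e^{-\rho\bar p}\,e^{-t}\,\frac{f(r)f(s)}{\sqrt{|rs|}}.
\end{equation}
Also $\int_{|r|\le\La}f(r)|r|^{-1/2}\,dr\le C\La^{1/2}(L^{-1/2}+\alpha)$. Hence
\begin{equation}\label{high}
\NN(H)^*(p)\le C\alpha(L^{-1}+\alpha^2)\La^2e^{-\rho\bar p}e^{-(p-\bar p)}.
\end{equation}
For $\delta/\ep<p\le\La-1$ we have $\Pi(p)\ge\delta^2\La^2/(C\mu(p))$. So \eqref{div} and~\eqref{high} give (iii) for $\mathcal TH$, if $\alpha$ is small and $L$ is large in terms of $\delta$.

Thus $\mathcal T$ maps $\mathcal X$ to itself. By~\eqref{div} and~\eqref{young}, it has Lipschitz constant $C/p_0<1/2$ in the norm $\|\cdot\|_1+\|\cdot\|_\infty$. Let $G_1\in\mathcal X$ be its fixed point. The five constants are now fixed, and we allow $C'$ to depend on them.

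\smallskip
\textbf{Step 4.} Take real $p\in[\delta/\ep,\La]$. If one of $q,r,s$ is negative, then $t\ge2\min\{|r|,|s|\}$ in~\eqref{triple}. So this part of the integral $\NN(G_1)(p)$ is at most $C'\La^{3/2}E(p)$ in absolute value.

In the remaining part, $q,r,s\in[0,p]$, and $2K(q,r)$ is a weighted mean of $m(q)$ and $m(r)$. The function $m=(P-1)/p^2$ decreases on $[0,\La]$, and $P>0$ on $[0,\La)$. By~\eqref{Psize}, $m(\La-1)>0$ and $m(\La/2)\ge1/C$. Hence $K>0$ on $[0,\La-1]^2$ and $K\ge1/C$ on $[0,\La/2]^2$.

Suppose that $G_1\ge0$ on $[0,p]$ and $G_1\ge\kappa E$ on $[0,p/2]$, with $\kappa>0$ independent of $h$. Keep only the triangle $q,r,s\le p/2$, which has area $p^2/8$. For small $h$ we get
\begin{equation}\label{pos}
\NN(G_1)(p)\ge\bigl(\kappa^3p^2/C-C'\La^{3/2}\bigr)E(p)\ge\kappa^3p^2E(p)/C'.
\end{equation}
If $p\le\La-1$, then $0<P(p)\le Cp^2$, and so $G_1(p)\ge\kappa^3E(p)/C'$.

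By (ii), $G_1\ge\pi E$ on $[0,\delta/\ep]$. Now double the interval repeatedly. On each new piece, \eqref{pos} shows that the continuous function $G_1$ has no first zero, and then gives a lower bound for $G_1/E$ independent of $h$. At most $\log_2(2\pi/\delta)+1$ doublings are needed to reach $\La-1$. Thus~\eqref{pos} applies at $p=\La$. Together with~\eqref{high}, it yields
\begin{equation}\label{N1}
\frac{\La^2E(\La)}{C'}\le\NN(G_1)(\La)\le C'\La^2E(\La),\qquad\int_{|p|\ge\La-1}\NN(G_1)^*\,dp\le C'\La^2E(\La).
\end{equation}

\smallskip
\textbf{Step 5.} Put $T:=\|G-G_1\|_1$. The difference $G-G_1$ vanishes for $|\Re p|\le p_0$. For $p_0<|\Re p|\le\La-1$, equation~\eqref{cubic} gives
$$
P(G-G_1)=\NN(G)-\NN(G_1)+Z.
$$
For $|\Re p|>\La-1$ the same holds with the extra term $\NN(G_1)$ on the right, and there $G-G_1=G$ is analytic. So \eqref{div}, \eqref{young}, \eqref{Z}, and~\eqref{N1} give
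$$
T\le CT/p_0+C|\beta|+C'\La E(\La).
$$
Here the constant in the first term does not depend on $p_0$, so that term is absorbed into the left side. By~\eqref{young} and~\eqref{Nbeta},
$$
\bigl|2\La\beta/b+\NN(G_1)(\La)\bigr|\le C|\beta|+C'\La E(\La).
$$
Since $\La\to\infty$ as $h\to0$, this and~\eqref{N1} prove the proposition.
\end{proof}

\subsection{No single kinks: passage near an equilibrium (Theorem~\ref{no})}\label{s-one}

The next lemma follows a solution from the center of a kink back to the preceding equilibrium. Its errors are \emph{relative}, which matters because $\omega$ will be exponentially small.

\begin{lemma}[Half of a kink]\label{half}
Fix $C_0>0$. Take a solution with
$$
\HH=0,\qquad\theta(0)=\pi,\qquad\theta'(0)>0,\qquad\zeta(0)=\zeta^-(0)+\omega,\qquad|\omega|\le C_0\ep.
$$
If $\omega=0$, then $z=z^-$. Otherwise $\theta$ vanishes at a point $-X<0$, and
$$
X=\log\frac{8\sqrt b}{|\omega|}+o(1),\qquad\zeta(-X)=e^{-i\La X}\omega\,(1+o(1)),\qquad\phi=\phi_0+o(1)\text{ on }[-X,0].
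$$
\end{lemma}

\begin{proof}
Put $d:=z-z^-$. At $x=0$, both $\theta'$ and $(\theta^-)'$ equal $2+O(\ep)$ by~\eqref{en}, and both $\zeta$ and $\zeta^-$ are $O(\ep)$. Subtract the two energies and use~\eqref{phi} and~\eqref{Y}. This gives $|d_{\theta'}(0)|\le C\ep|\omega|+C\ep^2\|d(0)\|$. Hence
$$
\|d(0)\|\le C\ep|\omega|,
$$
which settles the case $\omega=0$.

Let $\omega\ne0$. If $\theta>0$ on $(-\infty,0]$, then $\int_{-\infty}^0|z|\,dx<\infty$ by~\eqref{en}. Thus $z(-\infty)=0$ by~\eqref{lip}, and $z=z^-$ by Lemma~\ref{first}. This is a contradiction, so $X$ exists.

Fix a large $\ell$. By~\eqref{lip}, on $[-\ell,0]$ we have
\begin{equation}\label{near}
\|d\|+|d_\zeta-e^{i\La x}\omega|\le C_\ell\,\ep|\omega|.
\end{equation}
By Lemma~\ref{first}, it follows that $X>\ell$ for small $h$, and that $\theta_u(-\ell)=4e^{-\ell}(1+O(e^{-2\ell}))$.

On $[-X,-\ell]$ we have $|z|\asymp\theta_u$ by~\eqref{en}. Hence $\theta_u'=\theta_u(1+O(\theta_u^2))$ by~\eqref{us}. Integrating backwards, we get
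$$
\theta_u(x)=4e^x(1+O(e^{-2\ell})),\qquad|z(x)|\le Ce^x.
$$
At $x=-X$ we have $\theta=0$ and $\theta'=2\theta_u$. So~\eqref{en} gives
\begin{equation}\label{size}
|\zeta(-X)|=8\sqrt b\,e^{-X}\bigl(1+O(e^{-2\ell})+O(\ep)\bigr).
\end{equation}

Put $D:=\int_{-X}^{-\ell}|F(\phi)-F(\phi^-)|\,dx$. Integrate the equations for the components $d_{\theta_u}$ and $d_\zeta$ backwards from $-\ell$. Integrate the equation for $d_{\theta_s}$ forwards from $-X$, where $|d|\le Ce^{-X}$. In these directions the linear flows do not expand. Therefore, on $[-X,-\ell]$,
$$
\|d\|\le C_\ell\,\ep|\omega|+Ce^{-X}+CD.
$$
On the other hand, $|F(\phi)-F(\phi^-)|\le Ce^{2x}\|d\|$. For large $\ell$ we conclude that
$$
D\le C_\ell\,\ep|\omega|+Ce^{-2\ell}e^{-X}.
$$
Since $|\zeta^-(-X)|\le C\ep e^{-X}$, by~\eqref{near} we get
$$
|\zeta(-X)-e^{-i\La X}\omega|\le C_\ell\,\ep|\omega|+C(e^{-2\ell}+\ep)e^{-X}.
$$
Combine this with~\eqref{size}, let $h\to0$, and then let $\ell\to\infty$. The first two assertions follow. The third follows from~\eqref{near}, Lemma~\ref{first}, and the bound $|z|\le Ce^x$ on $[-X,-\ell]$.
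\end{proof}

Reflecting about $\pi$, we obtain the \emph{forward form} of the lemma. If instead $\zeta(0)=\zeta^+(0)+\omega$ with $0<|\omega|\le C_0\ep$, then $\theta(X)=2\pi$ at some point $X=\log(8\sqrt b/|\omega|)+o(1)$, and
$$
\zeta(X)-2\pi ib/\La=e^{i\La X}\omega\,(1+o(1)),\qquad\phi=\phi_0+o(1)\text{ on }[0,X].
$$

\begin{proof}[Proof of Theorem~\ref{no}]
By Lemma~\ref{red}(B), a travelling kink of charge $N$ gives a nonconstant solution with $z(-\infty)=0$ and $\theta(+\infty)=2\pi N$. Its energy is zero. By Lemma~\ref{energy}, after a change of sign $\theta'>0$ everywhere. By Lemma~\ref{first}, the solution is a translate of $z^-$. This proves uniqueness.

By~\eqref{beta} and Proposition~\ref{main}, the forward form of Lemma~\ref{half} applies to $z^-$ with $\omega=2i\beta\ne0$. So the strictly increasing function $\theta^-$ takes the value $2\pi$. Hence $|N|\ge2$.
\end{proof}

\subsection{Kinks of each higher charge: nested intervals (Theorem~\ref{yes})}\label{s-many}

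\begin{proof}[Proof of Theorem~\ref{yes}]
Fix $h$ and vary $c$. Let $x_k$ be the point where $\theta^-=k\pi$, if it exists; thus $x_1=0$. Put
$$
\beta_k:=\Im\zeta^-(x_k)-k\pi b/\La.
$$
Since $(\theta^-)'>0$, both $x_k$ and $\beta_k$ are continuous in $c$ wherever they are defined.

If $\beta_k=0$, then $z^-(x_k)$ is fixed by the reflection about $k\pi$. By uniqueness, $\phi^-(x_k+x)=2k\pi-\phi^-(x_k-x)$. So $\phi^-$ is a kink of charge $k$ with exponential tails. It remains to find a zero of $\beta_N$.

\smallskip
\textbf{Step 1: a recurrence.} If $x_{2j-1}$ exists, define $w_j\in\mathbb C$ by
$$
\zeta^-(x_{2j-1})-2(j-1)\pi ib/\La=\zeta^+(0)+2i\beta w_j.
$$
By~\eqref{beta}, $w_1=1$, and the right side also equals $\zeta^-(0)+2i\beta(w_j-1)$.

Suppose $3/4\le|w_j|\le5/4$. Apply the forward form of Lemma~\ref{half} to the solution translated by $x_{2j-1}$ and shifted by $-2(j-1)z_*$. It shows that $x_{2j}$ exists, and with $X_j:=x_{2j}-x_{2j-1}$,
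$$
\zeta^-(x_{2j})-2j\pi ib/\La=2i\beta\,e^{i\La X_j}w_j(1+o(1)).
$$
Now shift by $-2jz_*$ instead. By~\eqref{en}, $\theta$ goes on to reach the next multiple of $\pi$, so $x_{2j+1}$ exists. By~\eqref{en} and~\eqref{var}, the shifted $\zeta$ is $O(\ep)$ there. Thus Lemma~\ref{half} applies at $x_{2j+1}$ with $\omega=2i\beta(w_{j+1}-1)$. This $\omega$ is nonzero, because the shifted $\theta$ vanishes at $x_{2j}$.

Putting $X_j':=x_{2j+1}-x_{2j}$, we obtain
\begin{align}
w_{j+1}&=1+e^{i\La(X_j+X_j')}w_j(1+o(1)),\label{rec}\\
X_j,\ X_j'&=X_1-\log|w_j|+o(1),\label{times}\\
\beta_{2j}&=2\beta\Re\bigl(e^{i\La X_j}w_j(1+o(1))\bigr),\qquad\beta_{2j+1}=2\beta\bigl(\Re w_{j+1}-\tfrac12\bigr).\label{betas}
\end{align}
The errors are continuous in $c$ and uniform in $j$. By Proposition~\ref{main},
\begin{equation}\label{X1}
X_1=\pi\La/2-\log\La+O(1).
\end{equation}

\smallskip
\textbf{Step 2: the first interval.} Call a closed interval $I\subset J$ \emph{$j$-good} if the following conditions hold:
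\begin{itemize}
\item on $I$ the point $x_{2j-1}$ exists, $3/4\le|w_j|\le5/4$, and $w_j$ is never a negative real number;
\item each of the functions $\La X_j$ and $\La(X_j+X_j')$ has oscillation at least $6\pi$ on $I$.
\end{itemize}
The function $\lambda(c)\sqrt{1-c^2}$ has negative derivative. So over an interval of length $Ah$, the number $\La$ changes by at least $A/C-O(h)$. By~\eqref{times} and~\eqref{X1}, such an interval is $1$-good if $A$ is large enough.

\smallskip
\textbf{Step 3: induction.} Let $I$ be $j$-good. The principal argument of $w_j$ is continuous on $I$. So the number $e^{i\La X_j}w_j(1+o(1))$ in~\eqref{betas} has a continuous argument with oscillation greater than $2\pi$. Hence $\beta_{2j}$ vanishes somewhere on $I$.

Shrink $I$ so that the oscillation of $\La(X_j+X_j')$ is exactly $6\pi$. For $j=1$, by~\eqref{times}, this makes the oscillation of $\La X_1$ equal to $o(1/h)$. That remains true on all the later, smaller intervals.

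By~\eqref{rec}, the number $w_{j+1}-1$ takes both a positive and a negative real value on $I$. At the former point $w_{j+1}\ge7/4-o(1)$, and at the latter $|w_{j+1}|\le1/4+o(1)$. By~\eqref{betas}, $\beta_{2j+1}$ vanishes between these points.

Between them we also find an interval $I'$ on which $3/4\le|w_{j+1}|\le5/4$, with the two extreme values attained at the endpoints. On $I'$ the number $w_{j+1}$ is never negative, because $|w_{j+1}-1|\le5/4+o(1)<7/4$. By~\eqref{times},
$$
\La X_{j+1}=\La X_1-\La\log|w_{j+1}|+o(1/h),
$$
and the same holds for $\La X_{j+1}'$. Since $\La\asymp1/h$, both phases in the definition of a good interval change by at least $1/(Ch)$ between the endpoints of $I'$. So $I'$ is $(j+1)$-good.

By induction, each $\beta_N$ with $N\ge2$ vanishes in the original interval. The required smallness of $h$ does not depend on $N$.

\smallskip
\textbf{Step 4: the shape.} The intervals are nested, so $3/4\le|w_j|\le5/4$ for all $j\le N/2$ at the speed found. By~\eqref{times}, \eqref{X1}, and symmetry, the centers of consecutive kinks are at distance $\pi\La-2\log\La+O(1)$. By Lemmas~\ref{first} and~\ref{half},
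$$
\phi^-(x)=\sum_{j=1}^N\phi_0(x-x_{2j-1})+o(1).
$$
Returning to the variable $y=hx/\ep$ and using Lemma~\ref{prop}, we get the formulae of the theorem.
\end{proof}

\end{document}
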